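# Cohomological dimension of the moduli spaces of trigonal curves and of pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the moduli space of trigonal curves of genus $g\ge 5$ has no cohomology above degree $2g+2$, with any local coefficients, and that its rational cohomology in degree $2g+2$ is non-zero for $g\neq 6$. These facts follow from a vanishing theorem for Hurwitz spaces of every degree and from a Lefschetz theorem for the moduli space of pencils, which holds also when the Brill–Noether number is negative.

## 1. Introduction

This paper studies the highest degrees in which moduli spaces of curves with a pencil have cohomology. We work over $\mathbf C$, with $g\geq2$, and regard moduli spaces as orbifolds. A *local system* is a locally constant sheaf of finite-dimensional $\mathbf Q$-vector spaces. We write $\operatorname{cd}X$ for the largest $i$ such that $H^i(X;L)\neq0$ for some local system $L$.

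The rational cohomology of $\mathcal M_g$ was found by Looijenga [Loo] for $g=3$, by Tommasi [Tom] for $g=4$, and by Bergström and Wennink [BW] for $g=5$. For the trigonal locus $\mathcal T_g$, which has dimension $2g+1$, Zheng treated $g=5$ in [Zh1] and a stable range of low degrees in [Zh2]. Her computation in genus 5 produces a class in $H^{12}(\mathcal T_5;\mathbf Q)$, one degree above the dimension, and identifies it with the top weight class of $\mathcal M_5$. We prove that this behaviour persists in higher genus.

**Theorem 1.1.** *Let $g\geq5$. Then $\operatorname{cd}\mathcal T_g\le 2g+2$, and there is a surjection of mixed Hodge structures*
$$H^{2g+2}(\mathcal T_g;\mathbf Q)(4-g)\longrightarrow H^{4g-6}(\mathcal M_g;\mathbf Q).$$
*In particular $H^{2g+2}(\mathcal T_g;\mathbf Q)\ne0$ for $g\neq6$, and its dimension grows at least exponentially with $g$.*

The last assertion uses the theorem of Chan, Galatius and Payne [CGP]: the group $H^{4g-6}(\mathcal M_g;\mathbf Q)$ is non-zero for $g=3$, $g=5$ and $g\ge7$, and grows at least exponentially.

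The vanishing is a special case of a result for covers of any degree $d\ge2$. Let $\mathcal H_{d,g}$ be the Hurwitz space of degree $d$ maps $C\to P$, where $C$ and $P$ are smooth connected curves of genus $g$ and $0$. All ramification is allowed. Its dimension is $2g+2d-5$, and $\mathcal H_{3,g}=\mathcal T_g$ for $g\geq5$. For a partition $\mu$ of $d$ with $\ell$ parts, let $\mathcal H_g(\mu)$ be the space of such maps together with a point of $P$ over which the ramification profile is $\mu$. It is smooth of dimension $2g+d+\ell-4$.

**Theorem 1.2.** *For all $g,d\geq2$ and every partition $\mu$ of $d$,*
$$\operatorname{cd}\mathcal H_g(\mu)\le\dim\mathcal H_g(\mu),\qquad \operatorname{cd}\mathcal H_{d,g}\le 2g+3d-7.$$

Thus $\mathcal H_g(\mu)$ satisfies the vanishing theorem for affine varieties, even though its branch points are allowed to collide. The cohomological dimension of $\mathcal H_{d,g}$ exceeds its dimension by at most $d-2$, whatever the genus. For $\mathcal M_g$ the corresponding excess is $g-2$, by Harer [Har].

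Now allow base points. Let $\mathcal G_d$ be the moduli space of pairs consisting of a smooth curve of genus $g$ and a $g^1_d$ on it. It is smooth of dimension $2g+2d-5$ [ACG, Chapter XXI], and it maps properly to the universal Picard variety $\mathrm{Pic}^d$ over $\mathcal M_g$. In Section 2.3 we define natural classes $\xi\in H^2(\mathcal G_d;\mathbf Q)$ and $\beta\in H^4(\mathcal G_d;\mathbf Q)$.

**Theorem 1.3.** *Let $g,d\geq2$ and let $L$ be a local system on $\mathrm{Pic}^d$. The map*
$$\Phi_d\colon H_c^\bullet(\mathrm{Pic}^d;L)\otimes\mathbf Q[\xi,\beta]\longrightarrow H_c^\bullet(\mathcal G_d;L)$$
*is bijective in degrees at most $2g+d-4$ and injective in degree $2g+d-3$.*

**Corollary 1.4.** *For all $g,d\geq2$ we have $\operatorname{cd}\mathcal G_d=2g+4d-9$. If $d\geq4$, then $H^{2g+4d-9}(\mathcal G_d;\mathbf Q)=0$ and, up to a Tate twist,*
$$H^{2g+4d-10}(\mathcal G_d;\mathbf Q)\cong H^{4g-6}(\mathcal M_g;\mathbf Q).$$

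The connectedness and Lefschetz theorems of Fulton and Lazarsfeld [FL] and Debarre [Deb] concern one curve at a time. They require the Brill–Noether number $2d-g-2$ to be positive. Theorem 1.3 has no such hypothesis, and applies when the general curve carries no $g^1_d$ at all.

These results fall short of a computation of the cohomology of $\mathcal T_g$: we do not determine its Betti numbers, even in degree $2g+2$. Nor do we know whether the bound $2g+3d-7$ is attained for $d\geq4$.

The proof refines the Fox–Neuwirth stratification [FN] by means of monotone factorizations of permutations. Neither ingredient is new. Ellenberg, Tran and Westerland [ETW] applied the stratification to Hurwitz spaces with distinct branch points. Visy [Vis] used monotone factorizations to simplify the chain complexes arising from Bödigheimer's slit model of moduli spaces. Bianchi [Bi1, Bi2] developed Hurwitz spaces with colliding branch points, and proved a Koszul property of the symmetric groups which is the algebraic counterpart of our Section 3. We carry out the argument on the spaces themselves, so that it applies to all local systems and all ramification profiles. The passage to pencils needs this generality.

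Section 2 contains the topological and combinatorial preliminaries. Section 3 constructs the stratification, and Section 4 deduces the theorems.

## 2. Preliminaries

### 2.1. The lowest degree of compactly supported cohomology

For a space or orbifold $X$, let $c(X)$ be the least $i$ such that $H^i_c(X;L)\neq0$ for some local system $L$. We put $c(X)=\infty$ if there is no such $i$. If $X$ is smooth of complex dimension $m$, Poincaré duality gives
$$\operatorname{cd}X=2m-c(X).\tag{1}$$
In particular $c(X)\geq m$ for a smooth affine variety of dimension $m$, by the Andreotti–Frankel theorem.

**Lemma 2.1.**

a. *If $X$ has a finite filtration by closed subsets with successive differences $X_\alpha$, then $c(X)\geq\min_\alpha c(X_\alpha)$.*

b. *Let $q\colon E\to B$ be a topologically locally trivial fibration whose fibre $F$ is an algebraic variety. Then $c(E)\geq c(B)+c(F)$.*

c. *In the situation of b, suppose that $R^jq_!\mathbf Q=0$ for $j<s$ and that $\mathbf Q$ is a direct summand of $R^sq_!\mathbf Q$. Then $c(B)\geq c(E)-s$.*

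*Proof.* Part a follows from the long exact sequences in compactly supported cohomology. For b, use the spectral sequence
$$E_2^{i,j}=H^i_c(B;R^jq_!L)\Rightarrow H_c^{i+j}(E;L).$$
The sheaves $R^jq_!L$ are local systems, and they vanish for $j<c(F)$.

For c, we may assume that $a=c(B)$ is finite. Choose $L$ on $B$ with $H^a_c(B;L)\neq0$. In the spectral sequence for $q^*L$ we have $R^jq_!q^*L=L\otimes R^jq_!\mathbf Q$. All terms with $i<a$ or $j<s$ vanish, while $E_2^{a,s}\neq0$. This corner term survives, so $c(E)\le a+s$. $\square$

We will use part c in three cases: finite coverings and $\mathbf P^1$-bundles, where $s=0$, and torsors under the affine group $\mathbf C\rtimes\mathbf C^*$, where $s=3$.

### 2.2. Monotone factorizations

The *norm* $|\sigma|$ of $\sigma\in\mathfrak S_d$ is $d$ minus the number of cycles of $\sigma$. The *height* of a transposition is $h((a\,b))=\max(a,b)$.

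**Definition 1.** A *word* is a sequence $\tau=(\tau_1,\dots,\tau_m)$ of transpositions. It is *reduced* if $|\tau_1\cdots\tau_m|=m$, and *monotone* if $h(\tau_1)<\dots<h(\tau_m)$. Its *complexity* is the pair
$$\Big(\sum_ih(\tau_i),\ \#\{i<j: h(\tau_i)>h(\tau_j)\}\Big).$$
Complexities are ordered lexicographically.

Part a of the next lemma is classical.

**Lemma 2.2.**

a. *Every $\sigma\in\mathfrak S_d$ is the product of a unique monotone word. This word is reduced, and its letters generate a group with the same orbits as $\sigma$.*

b. *Suppose that a block of consecutive letters of a word is reduced but not monotone. Replacing it by the monotone word with the same product strictly lowers the complexity.*

*Proof.* Either $\sigma\in\mathfrak S_{d-1}$, or $\sigma=\sigma'\cdot(a\,d)$ for a unique $a<d$ and a unique $\sigma'\in\mathfrak S_{d-1}$. In the second case $d$ is inserted into the cycle of $\sigma'$ through $a$, so $|\sigma|=|\sigma'|+1$. Part a follows by induction on $d$.

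For b, let $\sigma$ be the product of the block. Let $N$ be the set of $v\in\{1,\dots,d\}$ that are not minimal in their cycle of $\sigma$, so that $|N|=|\sigma|$. The monotone word for $\sigma$ has $|\sigma|$ distinct heights, and each lies in $N$. Its set of heights is therefore $N$.

Each letter of a reduced word joins two cycles of the product of the preceding letters. Hence the letters of the block are the edges of a forest whose components are the cycles of $\sigma$. Root each component at its minimum. The edges then correspond to the vertices $v\in N$, each joined to its parent, and the edge corresponding to $v$ has height at least $v$.

So the sum of the heights in the block is at least $\sum_{v\in N}v$. If the inequality is strict, the replacement lowers the first entry of the complexity. Otherwise the heights in the block are exactly the elements of $N$, and the replacement sorts them. This removes at least one inversion inside the block. It does not change the number of inversions involving letters outside the block. $\square$

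### 2.3. Two classes on the space of pencils

Locally on $\mathcal G_d$ there is a universal line bundle $\mathcal L$ on the universal curve $\pi$, together with a universal rank two bundle $\mathcal V$ of sections. The pair is unique up to tensoring with a line bundle from the base. Both $\operatorname{End}\mathcal V$ and $(\det\mathcal V)^{g-1}\otimes\langle\mathcal L,\omega_\pi\rangle^{-1}$, where $\langle\,,\rangle$ is the Deligne pairing, are unaffected by this ambiguity and so exist globally. We obtain classes
$$\xi=c_1(\mathcal V)-\tfrac1{g-1}\,\pi_*\big(c_1(\mathcal L)\,c_1(\omega_\pi)\big),\qquad \beta=c_1(\mathcal V)^2-4c_2(\mathcal V).$$

## 3. The Fox–Neuwirth method with collisions

Fix $g$ and a partition $\mu$ of $d$ with $\ell$ parts, and put $n=2g-2+d+\ell$. Let $X$ be the space of pairs $(C,f)$, where $f$ is a meromorphic function with pole orders $\mu$ on a curve $C$ of genus $g$, together with a numbering of the $d$ sheets of $f$ over the half-plane $\operatorname{Im}z\ll0$. These objects have no automorphisms, and $X$ is a complex manifold of dimension $n$. Let $b\colon X\to\operatorname{Sym}^n\mathbf C$ send a point to the finite part of its branch divisor.

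**Proposition 3.1.** *We have $c(X)\geq n+1$.*

The rest of this section proves the proposition.

### 3.1. The topology of $X$

Let $x=(C,f)\in X$, and choose small disjoint discs $D_1,\dots,D_r$ around its finite branch points $w_1,\dots,w_r$. We recall the standard description of the deformations of $x$. One keeps the cover outside the discs, and replaces each local branch $u\mapsto w_j+u^e$ with $e\geq2$ by
$$u\mapsto w_j+u^e+a_2u^{e-2}+\dots+a_e.$$
The coefficients $a_i$ tend to zero exactly when the critical values tend to $w_j$, because the map from coefficients to critical values is finite and quasi-homogeneous.

In this way one obtains all covers of $D_j$ by a union of discs which have the given boundary and are branched near $w_j$. By Riemann–Hurwitz, a cover of a disc with boundary monodromy $\sigma$ is a union of discs if and only if its branch divisor has degree $|\sigma|$. This gives the following criterion.

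> $(*)$ A sequence $x_\nu$ converges to $x$ if and only if $b(x_\nu)\to b(x)$ and, for large $\nu$, the numbered covers $x_\nu$ and $x$ have the same monodromy over $\mathbf C\setminus\bigcup_j D_j$.

### 3.2. Encoding a cover by a word

Order $\mathbf C$ lexicographically, first by real part and then by imaginary part. Let $w_1<\dots<w_r$ be the finite branch points of $x$. For small $\varepsilon>0$ the function $\operatorname{Re}+\,\varepsilon\operatorname{Im}$ is strictly increasing on them.

Let $\gamma_j$ be the loop that comes from far below along the level line of this function through $w_j$, turns once around $w_j$, and returns. Its homotopy class does not depend on the small number $\varepsilon$. We choose the orientation so that a product $\gamma_j\gamma_{j+1}\cdots\gamma_{j'}$ is a simple loop around $w_j,\dots,w_{j'}$.

Let $\sigma_j$ be the monodromy along $\gamma_j$. The multiplicity of $w_j$ in $b(x)$ is $|\sigma_j|$. We record two pieces of data:

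- the sequence $z=(z_1\le\dots\le z_n)$ of branch points, repeated according to multiplicity;
- the word $\tau=(\tau_1,\dots,\tau_n)$ obtained by concatenating the monotone words of $\sigma_1,\dots,\sigma_r$.

Let $\mathcal W$ be the finite set of words of length $n$ whose letters generate a transitive group and whose product has cycle type $\mu$. By Riemann's existence theorem and Lemma 2.2a, the map $x\mapsto(z,\tau)$ is a bijection from $X$ to the set of pairs with $z$ weakly increasing, $\tau\in\mathcal W$, and
$$z_i=z_{i+1}\ \Longrightarrow\ h(\tau_i)<h(\tau_{i+1}).\tag{2}$$

### 3.3. The strata

For $I\subseteq\{1,\dots,n-1\}$ put $k=|I|+1$. Let $Q_I$ be the set of weakly increasing sequences $z$ such that $\operatorname{Re}z_i<\operatorname{Re}z_{i+1}$ exactly when $i\in I$. The entries of such a sequence lie on $k$ vertical lines.

As coordinates on $Q_I$ we take the positions of these lines, the lowest imaginary part on each line, and the gaps $\operatorname{Im}(z_{i+1}-z_i)$ for $i\notin I$. They give a homeomorphism
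$$Q_I\cong\mathbf R^{2k}\times[0,\infty)^{n-k}.\tag{3}$$

Let $X_I\subseteq X$ be the set of points with $z\in Q_I$, and let $X_{I,\tau}\subseteq X_I$ be the set of those with word $\tau$. Since $b$ is continuous, so is the map $z\colon X_I\to Q_I$. A limit of points of $X_I$ either lies in $X_I$ or has its branch points on fewer than $k$ vertical lines.

**Lemma 3.2.** *Let $x_\nu=(z^\nu,\tau)$ be a sequence in $X_{I,\tau}$ such that $z^\nu\to z\in Q_I$. Cut $\tau$ into blocks according to the maximal runs of equal entries of $z$. Then $x_\nu$ converges in $X$ if and only if every block is reduced. In that case the limit is $(z,\tau')$, where $\tau'$ is obtained by replacing each block by the monotone word with the same product.*

*Proof.* Let $w_1<\dots<w_r$ be the distinct entries of $z$, and choose small discs $D_j$ around them. For large $\nu$, the points of $z^\nu$ in $D_j$ are those indexed by the $j$-th block.

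Since $z^\nu$ and $z$ both lie in $Q_I$, no two vertical lines merge in the limit, and the order of the points on each line is preserved. Consequently the standard loop around $D_j$ is the product, in order, of the standard loops around the points of $z^\nu$ in $D_j$. The monodromy of $x_\nu$ along it is therefore the product $\sigma_j$ of the $j$-th block.

By $(*)$, a limit must have branch divisor $\sum_i z_i$ and monodromies $\sigma_1,\dots,\sigma_r$. A point of $X$ with these data exists exactly when each $|\sigma_j|$ equals the length of the $j$-th block. When it exists, it is the limit, again by $(*)$. Its encoding is $(z,\tau')$ by definition. $\square$

**Lemma 3.3.** *Let $s$ be the number of indices $i\notin I$ with $h(\tau_i)<h(\tau_{i+1})$. Then*
$$X_{I,\tau}\cong\mathbf R^{n+k-s}\times[0,\infty)^s.$$
*The closure of $X_{I,\tau}$ in $X_I$ is contained in the union of $X_{I,\tau}$ and the sets $X_{I,\tau'}$ with $\tau'$ of smaller complexity.*

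*Proof.* The map $z$ is a continuous bijection from $X_{I,\tau}$ to the subset of $Q_I$ defined by (2). If a sequence converges inside that subset, all the blocks in Lemma 3.2 are monotone. They are then reduced, and $\tau'=\tau$. Hence the inverse map is continuous too.

In the coordinates (3), condition (2) allows $s$ of the gaps to vanish and requires the others to be positive. This gives the homeomorphism. The last assertion follows from Lemmas 3.2 and 2.2b. $\square$

*Proof of Proposition 3.1.* Order the pairs $(I,\tau)$ first by $|I|$ and then by the complexity of $\tau$, breaking ties arbitrarily. By Lemma 3.3 and the remark preceding Lemma 3.2, the union of the sets $X_{I,\tau}$ over any initial segment is closed in $X$.

Each $X_{I,\tau}$ is contractible, so every local system on it is constant. If $s>0$, its compactly supported cohomology vanishes, because that of $[0,\infty)$ does. If $s=0$, this cohomology is concentrated in degree $n+k\geq n+1$. Now apply Lemma 2.1a. $\square$

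## 4. Application of the method

### 4.1. Hurwitz spaces

*Proof of Theorem 1.2.* Forgetting the numbering of the sheets makes $X$ a covering, of degree $d!$, of the moduli space of pairs $(C,f)$. The latter is a torsor over $\mathcal H_g(\mu)$ under the affine group, since it records a coordinate on $P$ with its pole at the marked point. Proposition 3.1 and two applications of Lemma 2.1c give
$$c(\mathcal H_g(\mu))\geq n-2=2g+d+\ell-4=\dim\mathcal H_g(\mu).$$
By (1), this is the first inequality of the theorem.

Let $\mathcal P\to\mathcal H_{d,g}$ be the universal target, which is a $\mathbf P^1$-bundle. It is stratified by the ramification profile over the marked point, and the strata are the spaces $\mathcal H_g(\mu)$. Since $\ell\geq1$, Lemma 2.1a gives $c(\mathcal P)\geq2g+d-3$. Lemma 2.1c then gives
$$c(\mathcal H_{d,g})\geq2g+d-3.\tag{4}$$
Therefore
$$\operatorname{cd}\mathcal H_{d,g}\le2(2g+2d-5)-(2g+d-3)=2g+3d-7.\qquad\square$$

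### 4.2. Adding a base point

For a space $Y$ over $\mathcal M_g$, write $Y'=Y\times_{\mathcal M_g}\mathcal M_{g,1}$, and call the marked point $p$. Adding $p$ to a line bundle identifies all the spaces $(\mathrm{Pic}^d)'$ with a single space $J$.

Adding $p$ to the base divisor of a pencil gives a closed embedding $\mathcal G'_{d-1}\hookrightarrow\mathcal G'_d$ over $J$. Its complement $U_d$ consists of the pencils of which $p$ is not a base point. Here $\mathcal G_1$ is empty.

**Lemma 4.1.** *We have $c(U_d)\geq2g+d-3$.*

*Proof.* Stratify $U_d$ by the degree $e$ of the moving part of the pencil, where $2\le e\le d$. A point of the $e$-th stratum consists of a point of $\mathcal H'_{e,g}$ and an effective divisor of degree $d-e$ on $C\setminus\{p\}$. This description is a homeomorphism, because it is obtained by restricting the proper map that adds a divisor to a pencil.

The stratum is thus a topologically locally trivial fibration over $\mathcal H'_{e,g}$. Its fibre $\operatorname{Sym}^{d-e}(C\setminus\{p\})$ is smooth and affine of dimension $d-e$. The space $\mathcal H'_{e,g}$ in turn fibres over $\mathcal H_{e,g}$ with fibre $C$. By (4) and Lemma 2.1b, the value of $c$ on the stratum is at least
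$$(2g+e-3)+(d-e)=2g+d-3.$$
This bound does not depend on $e$, so Lemma 2.1a finishes the proof. $\square$

*Proof of Theorem 1.3.* We first treat pointed curves. Pull $L$ back to $J$, and for every $e\geq2$ consider the map
$$\Phi'_e\colon H_c^\bullet(J;L)\otimes\mathbf Q[\xi,\beta]\longrightarrow H_c^\bullet(\mathcal G'_e;L).$$

Normalize the universal line bundle $\mathcal L$ to be trivial along $p$. Then $\mathcal V$ exists globally on $\mathcal G'_e$, and $\xi-c_1(\mathcal V)$ is pulled back from $J$. Restriction from $\mathcal G'_{e+1}$ to $\mathcal G'_e$ changes $\mathcal V$ only by a line bundle from $\mathcal M_{g,1}$. It therefore preserves $\beta$, and changes $\xi$ by a class from $H^2(J;\mathbf Q)$. So the maps $\Phi'_e$ are compatible with restriction, up to graded automorphisms of their common source.

By Lemma 4.1, the restriction
$$H^i_c(\mathcal G'_{e+1};L)\longrightarrow H^i_c(\mathcal G'_e;L)$$
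is bijective for $i\le2g+e-4$ and injective for $i=2g+e-3$. Hence, for every $e\geq d$, restriction from $\mathcal G'_e$ to $\mathcal G'_d$ is bijective for $i\le2g+d-4$ and injective for $i=2g+d-3$.

For $e\geq2g$, Riemann–Roch shows that $\mathcal G'_e$ is the Grassmann bundle of planes in a vector bundle of rank $e-g+1$ over $J$. The cohomology of the fibre is generated by $c_1(\mathcal V)$ and $c_2(\mathcal V)$, and its first relation lies in a degree that tends to infinity with $e$. By the Leray–Hirsch theorem, $\Phi'_e$ is bijective in all degrees up to $2g+d-3$ when $e$ is large. This proves the statement of the theorem for $\Phi'_d$.

It remains to remove the marked point. For the projection $q\colon Y'\to Y$, the map
$$\alpha\longmapsto\tfrac1{2g-2}\,q_*\big(c_1(\omega_q)\,\alpha\big)$$
is a left inverse of $q^*$ on compactly supported cohomology. Both maps commute with proper pullback over $\mathcal M_g$, and with multiplication by classes from $Y$. Thus $\Phi_d$ is a direct summand of $\Phi'_d$, and the theorem follows. $\square$

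### 4.3. The top cohomology of the space of pencils

We will use the following facts.

1. The hyperelliptic locus $\mathcal H_{2,g}$ has the rational cohomology of a point.
2. Let $\mathbf H$ be the local system with fibre $H^1(C;\mathbf Q)$. It has no cohomology on $\mathcal H_{2,g}$, with or without supports, since the hyperelliptic involution acts on it by $-1$.
3. The map $\mathrm{Pic}^d\to\mathcal M_g$ is smooth and projective. By Deligne's degeneration theorem, for every local system $L$ on $\mathcal M_g$,
$$H^i_c(\mathrm{Pic}^d;L)\cong\bigoplus_jH_c^{i-j}(\mathcal M_g;L\otimes\wedge^j\mathbf H).\tag{5}$$
The summand with $j=0$ is embedded by pullback.
4. There is a finite covering of $\mathcal M_g$ with non-zero rational cohomology in degree $4g-5$, by Fullarton and Putman [FP].

*Proof of Corollary 1.4.* The space $\mathcal G'_d$ has a closed filtration with differences $U_2,\dots,U_d$. Lemmas 4.1 and 2.1a give $c(\mathcal G'_d)\geq2g-1$. Since pullback to $\mathcal G'_d$ is injective, $c(\mathcal G_d)\geq2g-1$ as well.

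By fact 4 and duality, there is a local system $L$ with $H_c^{2g-1}(\mathcal M_g;L)\neq0$. As $2g-1\le2g+d-3$, this group injects into $H_c^{2g-1}(\mathcal G_d;L)$, by (5) and Theorem 1.3. So $c(\mathcal G_d)=2g-1$, and (1) gives $\operatorname{cd}\mathcal G_d=2g+4d-9$.

Next apply Theorem 1.3 with $d=2$, where $\mathcal G_2=\mathcal H_{2,g}$. It shows that $H^i_c(\mathcal M_g;L)$ injects into $H^i_c(\mathcal H_{2,g};L)$ for $i\le2g-1$ and every $L$. Hence $H^i_c(\mathcal M_g;L)=0$ for $i<2g-1$, in agreement with [Har]. Facts 1 and 2 also give
$$H_c^{2g-1}(\mathcal M_g;\mathbf Q)=0,\qquad H_c^{2g-1}(\mathcal M_g;\mathbf H)=0.$$
The first of these is the known vanishing theorem of [CFP] and [MSS].

By (5), it follows that
$$H_c^{i}(\mathrm{Pic}^d;\mathbf Q)=0\ \text{ for } i<2g,\qquad H_c^{2g}(\mathrm{Pic}^d;\mathbf Q)=H_c^{2g}(\mathcal M_g;\mathbf Q).$$
For $d\geq4$, Theorem 1.3 transfers both statements to $\mathcal G_d$. Their Poincaré duals are the remaining assertions. $\square$

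### 4.4. Trigonal curves

*Proof of Theorem 1.1.* A trigonal curve of genus $g\geq5$ has a unique $g^1_3$, so $\mathcal T_g=\mathcal H_{3,g}$. Theorem 1.2 gives $\operatorname{cd}\mathcal T_g\le2g+2$.

The complement of $\mathcal T_g$ in $\mathcal G_3$ consists of hyperelliptic pencils with one base point. It is thus the universal curve over $\mathcal H_{2,g}$. This space is smooth of dimension $2g$, and by facts 1 and 2 it has the rational cohomology of $\mathbf P^1$. Its compactly supported rational cohomology therefore lies in degrees $4g-2$ and $4g$. Consequently
$$H^{2g}_c(\mathcal T_g;\mathbf Q)\cong H^{2g}_c(\mathcal G_3;\mathbf Q).$$

By Theorem 1.3 with $d=3$, together with (5), pullback embeds $H^{2g}_c(\mathcal M_g;\mathbf Q)$ into this group. All the maps involved are morphisms of mixed Hodge structures. Since $\dim\mathcal M_g-\dim\mathcal T_g=g-4$, the Poincaré dual of the embedding is a surjection
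$$H^{2g+2}(\mathcal T_g;\mathbf Q)(4-g)\longrightarrow H^{4g-6}(\mathcal M_g;\mathbf Q).$$
The non-vanishing and the growth now follow from [CGP]. $\square$

For $g=5$ the source of this map is $\mathbf Q(-12)$ by [Zh1], and so is the target by [BW]. The surjection is then the isomorphism observed in [Zh1].

## References

- **[ACG]** E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of algebraic curves, Volume II*, Springer, 2011.
- **[Bi1]** A. Bianchi, *Partially multiplicative quandles and simplicial Hurwitz spaces*, arXiv preprint, 2021.
- **[Bi2]** A. Bianchi, *Moduli spaces of Riemann surfaces as Hurwitz spaces*, Adv. Math. 430 (2023).
- **[BW]** J. Bergström, T. Wennink, *Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves*, arXiv:2603.26962.
- **[CFP]** T. Church, B. Farb, A. Putman, *The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension*, Int. Math. Res. Not. (2012).
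- **[CGP]** M. Chan, S. Galatius, S. Payne, *Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$*, J. Amer. Math. Soc. 34 (2021).
- **[Deb]** O. Debarre, *Théorèmes de Lefschetz pour les lieux de dégénérescence*, Bull. Soc. Math. France 128 (2000).
- **[ETW]** J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.
- **[FL]** W. Fulton, R. Lazarsfeld, *On the connectedness of degeneracy loci and special divisors*, Acta Math. 146 (1981).
- **[FN]** R. Fox, L. Neuwirth, *The braid groups*, Math. Scand. 10 (1962).
- **[FP]** N. Fullarton, A. Putman, *The high-dimensional cohomology of the moduli space of curves with level structures*, J. Eur. Math. Soc. 22 (2020).
- **[Har]** J. Harer, *The virtual cohomological dimension of the mapping class group of an orientable surface*, Invent. Math. 84 (1986).
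- **[Loo]** E. Looijenga, *Cohomology of $\mathcal M_3$ and $\mathcal M_3^1$*, Contemp. Math. 150 (1993).
- **[MSS]** S. Morita, T. Sakasai, M. Suzuki, *Abelianizations of derivation Lie algebras of the free associative algebra and the free Lie algebra*, Duke Math. J. 162 (2013).
- **[Tom]** O. Tommasi, *Rational cohomology of the moduli space of genus 4 curves*, Compos. Math. 141 (2005).
- **[Vis]** B. Visy, *Factorable groups and their homology*, doctoral thesis, Universität Bonn.
- **[Zh1]** A. Zheng, *Rational cohomology of the moduli space of trigonal curves of genus 5*, arXiv preprint, 2020.
- **[Zh2]** A. Zheng, *Stable cohomology of the moduli space of trigonal curves*, Int. Math. Res. Not. (2024).
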